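# Optimal Balanced Allocations with Deletions in the Heavily Loaded Case

Claude

*Autonomous unpublished manuscript*

**Abstract.** An oblivious adversary inserts and deletes balls, keeping at most $m$ present. Each new ball must be placed in one of $d\ge2$ random bins out of $n$, and is never moved. Without deletions, the optimal maximum load is $m/n+\ln\ln n/\ln d+O(1)$. With deletions, Bansal and Kuszmaul showed that the greedy rule fails, and gave a strategy achieving $m/n+O(\log m)$. We give a strategy achieving $m/n+\ln\ln n/\ln d+O(1)$ with high probability, for every $m$ and at any given time. Thus adversarial deletions cost only an additive constant. We also obtain Vöcking's optimal bound for asymmetric choices, and bounds independent of $m$ for $(1+\beta)$-choice and graphical allocation. The strategy is an exact Gibbs sampler, so its stationary law is preserved by every sequence of operations. We bound that law by a steady-state layered induction.

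## 1. Introduction

### 1.1 The model

We use the insertion/deletion model of Bansal and Kuszmaul [3]. There are $n\ge2$ bins and a bound $m\ge1$ known to the strategy. An adversary fixes in advance a finite or infinite sequence of operations. Each operation inserts a new ball or deletes a specified ball, and at most $m$ balls are present at any time.

Each new ball receives a random list of bins, its *options*, independently of the past. The strategy must immediately place the ball in one of them, and may never move it. The *overload* is the maximum load minus $m/n$.

For fixed $d\ge2$ we consider the two standard ways of drawing options.

* **(U)** The $d$ options are independent and uniform.
* **(V)** Here $d$ divides $n$, and the bins are split into $d$ equal groups. One uniform option is drawn independently from each group, as in Vöcking [14].

Let $\phi_d\in(1,2)$ solve $\sum_{k=1}^d\phi_d^{-k}=1$, and put
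$$
\Lambda=\frac{\ln\ln n}{\ln d}\quad\text{for (U)},\qquad
\Lambda=\frac{\ln\ln n}{d\ln\phi_d}\quad\text{for (V)}.
$$
Implicit constants may depend on $d$.

### 1.2 Previous results

Without deletions, overload $\Lambda+O(1)$ is achievable with high probability. For $m=n$ this is due to Azar, Broder, Karlin and Upfal [2] and to Vöcking [14]. For all $m$ it is due to Berenbrink, Czumaj, Steger and Vöcking [6].

With adversarial deletions, the best bounds we know of are the following.

| Source | Options | Overload |
|---|---|---|
| Cole et al. [9], Vöcking [14] | $d$ | $\Lambda+O(1+m/n)$ |
| Bender et al. [4] | $3$ | $O\big(\log\log n+\sqrt{(m/n)\log(m/n)}\big)$ |
| Bansal and Kuszmaul [3] | $2$ | $O(\log m)$, with probability $1-1/\mathrm{poly}(m)$ |

Whether the insertion-only bounds survive deletions when $m\gg n$ is a question more than two decades old; see [3] for its history. Bansal and Kuszmaul proved that the greedy rule can be forced to overload $\Omega(\sqrt m)$ on four bins. Their strategy ModulatedGreedy recovers the bound $O(\log m)$. This left open whether any strategy achieves $O(\log\log n)$, or indeed any bound independent of $m$.

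Two recent results obtain small overload in other models. Berenbrink, Friedetzky, Kling and Nagel [7] prove $\log\log n+O(1)$ when deletions are random. Bender, Kuszmaul, Shi and Silver [5] obtain $O(1)$ by moving an expected $O(\log\log(m/n))$ balls per operation.

### 1.3 New results

**Theorem 1.** *For every $d\ge2$ there is a constant $C$ with the following property. For each of (U) and (V), and for all $n$ and $m$, there is a strategy such that, for every operation sequence, every time and every integer $r\ge1$,*
$$
\Pr[\text{overload}>\Lambda+Cr]\le n^{-r}.
$$

For example, with two choices and $m=n^2$, the overload drops from $O(\log n)$ to $\log_2\ln n+O(1)$. For $m\ge n$ and failure probability $1/\mathrm{poly}(m)$, the theorem gives $\log_2\ln n+O(\log m/\log n)$ in place of $O(\log m)$.

The theorem is optimal in three respects, even without deletions.

1. For (U) and every $m\ge n$, the greedy rule is optimal among online strategies [2] and has overload $\Lambda\pm O(1)$ with high probability [6].
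2. For $m=n$, no way of sampling $d$ options improves on the value of $\Lambda$ for (V) by more than an additive constant [14].
3. The linear dependence on $r$ is necessary for (U). After $m-k$ insertions, some bin has load at least $(m-k)/n$. With probability $n^{-dk}$, all options of the next $k$ balls equal that bin. The overload is then at least $k/2$.

Our second result covers weaker forms of choice. For $S\subseteq[n]$, write
$$D(S)=\Pr[\text{all options of a new ball lie in }S].$$

**Theorem 2.** *Let $0<\beta\le1$. Suppose that $D(S)\le x-\beta x(1-x)$ for every $S$, where $x=|S|/n$. Then there is a strategy such that, for every operation sequence, every time and every $\delta\in(0,1)$, the overload is at most $(4\ln(2n/\delta)+9)/\beta$ with probability at least $1-\delta$.*

The hypothesis holds with equality for the $(1+\beta)$-choice process, in which a ball has two independent uniform options with probability $\beta$ and one otherwise.

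It also holds when the options are the endpoints of a uniform edge of a $\Delta$-regular graph with conductance $\beta=\min_{0<|S|\le n/2}e(S,S^c)/(\Delta|S|)$. Indeed, in that case
$$D(S)=x-\frac{e(S,S^c)}{\Delta n}\le x-\beta\min(x,1-x).$$

The previous bounds with deletions were $O(\beta^{-1}\log m)$ for the first process and $\mathrm{polylog}\,m$ for well-connected regular graphs [3]. Theorem 2 matches the order of the insertion-only bounds of Peres, Talwar and Wieder [13].

### 1.4 Method and credit

Our starting point is the steady-state analysis of balanced routing by Anagnostopoulos, Kontoyiannis and Upfal [1]. They apply the layered induction of [2] to a system in equilibrium under arrivals and departures. A bound on the total load gives the bottom layer. Each further layer is small because it is filled slowly and emptied at a normal rate.

An adversary supplies neither an equilibrium nor a departure rate. We therefore construct a reversible law that every operation sequence preserves, and run the induction on that law. The total excess over $\lceil m/n\rceil$ replaces the total load, and detailed balance replaces the comparison of rates.

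Several ingredients have precedents. The stone game of [3] maintains an exchangeable law, namely sampling without replacement, which two choices can follow while the loads remain close enough. Routing weights of the form $\Psi(y+e_i)/\Psi(y)$ are familiar from the Gibbs sampler [11] and from insensitive load balancing [8]. Padding with dummy balls is used in [5]. Interleaving the levels of the groups in (V) follows [14, 6].

The main new ingredient is a function $\Psi$ whose Gibbs sampler can be implemented with $d$ options in *every* state, and whose law has the optimal doubly exponential tail.

## 2. Allocation as Gibbs sampling

A *load vector* is an element $\ell\in\mathbb Z_{\ge0}^n$. Write $|\ell|=\sum_i\ell_i$, and let $e_i$ be the $i$th unit vector. For a positive function $\Psi$ on load vectors, define
$$
w_i(y)=\frac{\Psi(y+e_i)}{\Psi(y)},\qquad p_i(y)=\frac{w_i(y)}{\sum_jw_j(y)}.
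$$
Let $\pi$ be the probability law on $\{\ell:|\ell|=m\}$ given by
$$
\pi(\ell)\propto\frac{\Psi(\ell)}{\prod_i\ell_i!}.
$$
Call $\Psi$ *feasible* if
$$
\sum_{i\in S}p_i(y)\ge D(S)\qquad\text{for all load vectors $y$ and all }S\subseteq[n].\tag{1}
$$

**Lemma 3.** *If $\Psi$ is feasible, there is a strategy such that, for every operation sequence and at every time, the load vector is coordinatewise at most a random vector with law $\pi$.*

*Proof.* Fix $y$. For any family $\mathcal F$ of option lists, let $S$ be the set of bins occurring in them. By (1), the random option list $O$ satisfies
$$\Pr[O\in\mathcal F]\le D(S)\le\sum_{i\in S}p_i(y).$$
This is the weighted Hall condition. By the max-flow min-cut theorem, $O$ can be coupled with a bin $I$ of law $p(y)$ so that $I\in O$ always. A strategy that sees $O$ and draws $I$ from its conditional law therefore places the ball according to $p(y)$.

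The strategy keeps $m$ *slots*, and slot $b$ stores a bin $\sigma_b$. Let $\ell(\sigma)$ count the slots storing each bin. Initially all slots are free, and $\sigma\in[n]^m$ is drawn from the law $\mu(\sigma)\propto\Psi(\ell(\sigma))$.

* **Insertion.** Take the first free slot $b$, and let $y=\ell(\sigma)-e_{\sigma_b}$. Place the ball in an option $I$ with law $p(y)$. Set $\sigma_b=I$ and assign slot $b$ to the ball.
* **Deletion.** Mark the ball's slot as free, and leave $\sigma$ unchanged.

The sequence of slots used depends only on the operation sequence, so it is deterministic. An insertion resamples one fixed coordinate of $\sigma$ from its conditional law under $\mu$ given the others. Hence $\sigma$ has law $\mu$ at every time, and $\ell(\sigma)$ has law $\pi$. Each present ball lies in the bin stored in its slot, so the true loads are at most $\ell(\sigma)$. ∎

## 3. A feasible law for $d$ choices

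### 3.1 Definition

We treat both schemes together, using the following parameters.

| | $g$ | $\theta$ | $s_k$ for $1\le k\le d-1$ | $c_i$ |
|---|---|---|---|---|
| (U) | $1$ | $d$ | $1$ | $0$ |
| (V) | $d$ | $\phi_d$ | $k$ | the group of bin $i$, in $\{0,\dots,d-1\}$ |

In both cases $\Lambda=\ln\ln n/(g\ln\theta)$, $1\le s_k\le g$, and
$$
\theta^{-g}+\sum_{k=1}^{d-1}\theta^{-s_k}=1,\qquad \theta^g\le2^d.\tag{2}
$$

Put $L=\lceil m/n\rceil$. The *height* of bin $i$ is $h_i(\ell)=g(\ell_i-L)-c_i$. Adding a ball raises it by $g$. Also, $h_i\ge1$ exactly when $\ell_i>L$, and $h_j<h_i$ implies $\ell_j\le\ell_i$. For $u\in\mathbb Z$, let
$$
N_u(\ell)=\#\{i:h_i\ge u\},\qquad X_u(\ell)=\#\{i:h_i\ge u,\ h_i\equiv u \pmod g\}.
$$
For (U), both simply count the bins with load at least $L+u$. The *excess* is
$$
\operatorname{ex}(\ell)=\sum_i(\ell_i-L)_+=\sum_{u\ge1}X_u(\ell).
$$

Fix the constants
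$$Q=2^d,\qquad K=6d^2Q,\qquad \alpha=\frac1{8d^2},$$
and define
$$
f(t)=\min\Big\{1,\frac t{\alpha n}\Big\},\qquad
F(t_1,\dots,t_g)=\max\Big\{\prod_{k=1}^{d-1}f(t_{s_k}),\ f(t_g)^Q\Big\}.
$$
For (U), this is $F(t)=f(t)^{d-1}$. On positive arguments $0<F\le1$. If $\mathbf t\le\mathbf t'\le\lambda\mathbf t$ coordinatewise, with $\lambda\ge1$, then
$$
F(\mathbf t)\le F(\mathbf t')\le\lambda^QF(\mathbf t).\tag{3}
$$
Writing $a\vee b=\max(a,b)$, we set
$$
\boxed{\ \Psi(\ell)=\prod_{u\ge1}\ \prod_{j=1}^{X_u(\ell)}\ \frac45\,F\big(N_{u-1}(\ell)\vee Kj,\ \dots,\ N_{u-g}(\ell)\vee Kj\big).\ }\tag{4}
$$

There is one factor for each ball above level $L$. It penalizes that ball according to how sparse the layers just below it are. Adding a ball also changes the factors of other balls, and the truncation at $Kj$ makes the total of these changes small.

### 3.2 The weights

**Lemma 4.** *Let $y$ be a load vector and $i$ a bin. Put $z=y+e_i$, $u=h_i(z)$ and $F_i=F(N_{u-1}(z),\dots,N_{u-g}(z))$. Then*
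$$
\tfrac45F_i\le w_i(y)\le\tfrac65 .
$$
*If $u\ge1$, then also $w_i(y)\le K^QF_i$.*

*Proof.* Passing from $y$ to $z$ increases $X_u$ and each of $N_{u-g+1},\dots,N_u$ by one. No other count changes.

First consider the factors already present in $\Psi(y)$, and increase the $g$ counts $N_t$ one at a time. Raising $N_t$ from $a$ to $a+1$ affects the factor indexed by $(u',j)$ only if $t<u'\le t+g$ and $Kj\le a$. There are at most $ga/K$ such factors, and none if $a=0$. By (3), each is multiplied by a number in $[1,(1+1/a)^Q]$. Their product is therefore multiplied by a number in $[1,e^{gQ/K}]$. After all $g$ changes, the multiplier lies in
$$[1,e^{g^2Q/K}]\subseteq[1,e^{1/6}]\subseteq[1,6/5].$$

If $u\le0$, there is no new factor and we are done. If $u\ge1$, there is one new factor, with $j=X_u(z)$. For $1\le k\le g$ we have $j\le N_{u-k}(z)$, so
$$N_{u-k}(z)\le N_{u-k}(z)\vee Kj\le KN_{u-k}(z).$$
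By (3), the new factor lies between $\frac45F_i$ and $\frac45\min\{1,K^QF_i\}$. Since $\frac45\cdot\frac65<1$, all the claims follow. ∎

Call bin $i$ *high* in $y$ if $N_{h_i(y)}(y)<\alpha n$. Applying this inequality to a lowest high bin shows that there are fewer than $\alpha n$ high bins.

In the notation of Lemma 4, $N_{u-g}(z)=N_{h_i(y)}(y)$. If $i$ is not high, it follows that $F_i=1$. Thus
$$
w_i(y)\ge\tfrac45\qquad\text{whenever $i$ is not high in $y$.}\tag{5}
$$

**Lemma 5.** *The function (4) is feasible.*

*Proof.* Fix $y$. Lemma 4 gives $p_i\ge2F_i/(3n)$ for every $i$.

Let $\xi_i$ be the probability that $i$ is an option and no option is lower than $i$ in $y$. With $z$ and $u$ as in Lemma 4, we claim that
$$
\xi_i\le\frac{d^d}{n}\prod_{k=1}^{d-1}\frac{N_{u-s_k}(z)}n.\tag{6}
$$
For (U), this follows from $\xi_i\le(d/n)(N_{u-1}(y)/n)^{d-1}$.

For (V), bin $i$ has height $u-d$ in $y$, and is an option with probability $d/n$. The other groups have heights congruent to $u-1,\dots,u-(d-1)$ modulo $d$. If the option with residue $u-k$ is not lower than $i$, its height is at least $u-k$. This has probability at most $dN_{u-k}(y)/n$. Independence and $N_t(y)\le N_t(z)$ give (6).

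If $i$ is high, then $N_{u-s_k}(z)\le N_{u-g}(z)<\alpha n$ for every $k$. Therefore
$$
p_i\ge\frac2{3n}(8d^2)^{d-1}\prod_{k=1}^{d-1}\frac{N_{u-s_k}(z)}n\ge\xi_i
\qquad\text{for every high bin }i.\tag{7}
$$

Now fix $S$ and put $x=|S|/n$.

*Case $x\le1/(2d^2)$.* For $i\in S$, consider the event that all options lie in $S$ and $i$ is a lowest option. If $i$ is high, this event has probability at most $p_i$, by (7). Otherwise, in either scheme, its probability is at most
$$\frac dn\cdot dx\le\frac1{2n}\le p_i.$$
Summing over $i\in S$ proves (1).

*Case $x>1/(2d^2)$.* There are fewer than $\alpha n<|S|/4$ high bins. By (5), the total weight of $S$ is at least $\frac35|S|$. The total weight of its complement is at most $\frac65(n-|S|)$. Hence
$$
\sum_{i\in S}p_i\ge\frac x{2-x}\ge x^2\ge x^d\ge D(S).
$$
The last step is an equality for (U), and is the arithmetic–geometric mean inequality for (V). ∎

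## 4. Layered induction in the steady state

Throughout this section, $\pi$ is the law defined by (4). Fix an integer $r\ge1$, and let
$$G=\{\ell:\ |\ell|=m,\ \operatorname{ex}(\ell)\le50rn\}.$$

### 4.1 The bottom layer

**Lemma 6.** $\pi(G^c)\le e^{-rn}$.

*Proof.* Let $\ell^*$ have total $m$ and all entries in $\{\lfloor m/n\rfloor,\lceil m/n\rceil\}$. It minimizes $\prod_i\ell_i!$ among vectors of total $m$, and $\Psi(\ell^*)=1$. So
$$
\pi(\ell)\le\frac{\pi(\ell)}{\pi(\ell^*)}\le\Psi(\ell)\le(4/5)^{\operatorname{ex}(\ell)}.
$$
If $|\ell|=m$, then
$$\sum_i|\ell_i-L|=2\operatorname{ex}(\ell)+nL-m\le2\operatorname{ex}(\ell)+n.$$
With $\lambda=(4/5)^{1/4}$, this gives
$$
\sum_{|\ell|=m}(4/5)^{\operatorname{ex}(\ell)/2}
\le\lambda^{-n}\sum_{v\in\mathbb Z^n}\lambda^{\sum_i|v_i|}
=\Big(\frac{1+\lambda}{\lambda(1-\lambda)}\Big)^n\le38^n\le e^{4n}.
$$
Consequently $\pi(G^c)\le(4/5)^{25rn}e^{4n}\le e^{-5rn+4n}\le e^{-rn}$. ∎

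A bin of height at least $gq$ contributes at least $q$ to the excess. Thus, for every integer $B\ge1$,
$$
N_{50rgB}\le n/B\quad\text{on }G.\tag{8}
$$

### 4.2 From one layer to the next

**Lemma 7.** *Let $u\ge100rg+2g$ be an integer. Let $a_1,\dots,a_g>0$ satisfy*
$$\rho:=3K^QF(a_1,\dots,a_g)\le\tfrac12.$$
*Put $A=G\cap\{N_{u-k}\le a_k\text{ for }1\le k\le g\}$. Then, for all integers $q,t\ge1$,*
$$
\pi\big(A\cap\{N_{u+g(q-1)}\ge t\}\big)\le\Big(\frac{2e\,a_g\,\rho^q}t\Big)^t.
$$

*Proof.* Define $o_i(\ell)=\lfloor(h_i(\ell)-u)/g\rfloor+1$. Removing a ball from bin $i$ lowers $o_i$ by one. We have $o_i\ge q$ exactly when $h_i\ge u+g(q-1)$, and $o_i=0$ exactly when $u-g\le h_i<u$.

For a set $T$ of $t$ bins and $\mathbf k\in\mathbb Z_{\ge0}^T$, let
$$A_T(\mathbf k)=\{\ell\in A:\ o_i(\ell)=k_i\text{ for all }i\in T\}.$$
We claim that
$$
\pi(A_T(\mathbf k))\le\rho\,\pi(A_T(\mathbf k-e_i))\qquad\text{if $i\in T$ and }k_i\ge1.\tag{9}
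$$

Take $z\in A_T(\mathbf k)$ and put $y=z-e_i$. Since $h_i(z)\ge u$, we have $N_{h_i(z)-s}(z)\le a_s$ for $1\le s\le g$. Lemma 4 then gives $w_i(y)\le\rho/3$.

Let $R(y)$ be the set of bins that are not high in $y$ and have height below $u-2g$ in $y$. By (8) with $B=2$,
$$|R(y)|\ge n/2-\alpha n\ge15n/32.$$
For each $j\in R(y)$, the vector $y+e_j$ lies in $A_T(\mathbf k-e_i)$, for three reasons.

* Every bin of $T$ has height at least $u-g$ in $y$, so $j\notin T$.
* The new height of $j$ is below $u-g$, so $N_v(y+e_j)\le N_v(z)$ for all $v\ge u-g$.
* Since $z_i>L$, we have $\operatorname{ex}(y+e_j)\le\operatorname{ex}(y)+1=\operatorname{ex}(z)$.

Moreover $y_j\le y_i$, so by (5),
$$
\frac{\pi(z)}{\pi(y+e_j)}=\frac{w_i(y)}{w_j(y)}\cdot\frac{y_j+1}{y_i+1}\le\frac{5\rho}{12}.
$$
Averaging over $j\in R(y)$ gives
$$
\pi(z)\le\frac\rho n\sum_{j\in R(z-e_i)}\pi(z-e_i+e_j).
$$
For each of the $n$ values of $j$, the map $z\mapsto z-e_i+e_j$ is injective. Summing over $z$ proves (9).

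Iterate (9), and sum over all $\mathbf k$ whose entries are at least $q$. Since $\sum_{k\ge q}\rho^k\le2\rho^q$,
$$
\pi\big(A\cap\{o_i\ge q\text{ for all }i\in T\}\big)\le(2\rho^q)^t\,\pi(A_T(\mathbf 0)).
$$
A vector in $A$ has at most $a_g$ bins with $o_i=0$. Hence
$$\sum_{|T|=t}\pi(A_T(\mathbf 0))\le \frac{a_g^t}{t!}\le\Big(\frac{ea_g}t\Big)^t.$$
A union bound over $T$ finishes the proof. ∎

### 4.3 Proof of Theorem 1

By Lemmas 3 and 5, it suffices to bound the maximum load under $\pi$. Assume first that $n\ge n_0$, where $n_0$ is a sufficiently large constant depending only on $d$.

**Step 1: the thresholds.** Put $\kappa=1/(6e^2K^Q)$ and
$$b_k=\kappa\alpha n\exp(-\theta^k)\qquad(k\ge0).$$
Then $f(b_k)=\kappa\exp(-\theta^k)$. For $k\ge g$, the two relations in (2) give
$$
b_{k-g}\prod_{j=1}^{d-1}f(b_{k-s_j})=\kappa^{d-1}b_k,\qquad b_{k-g}\,f(b_{k-g})^Q\le\kappa^Qb_k.
$$
Both right-hand sides are at most $\kappa b_k$. Hence
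$$
\rho_k:=3K^QF(b_{k-1},\dots,b_{k-g})\le\frac{b_k}{2e^2b_{k-g}}\le\frac12.\tag{10}
$$

Choose an integer $B\ge4$, depending only on $d$, with $1/B\le\kappa\alpha\exp(-\theta^g)$. Put $u_0=50rgB$, so that $u_0\ge100rg+2g$. By (8),
$$
N_{u_0+k}\le b_k\quad\text{on $G$, for }0\le k<g.\tag{11}
$$
Let $k^*$ be the least $k\ge g$ with $b_k\le\sqrt n$. Then $k^*\le\ln\ln n/\ln\theta+g$. Put $u_1=u_0+k^*+gr$.

**Step 2: down to $\sqrt n$ bins.** We show that
$$
\pi\big(G\cap\{N_{u_1}>\sqrt n\}\big)\le n^{-r}/3.\tag{12}
$$

Suppose first that $r\le n^{1/4}$. On the event in (12), there is a least $k\in[g,k^*]$ with $N_{u_0+k}>b_k\vee\sqrt n$. By minimality, (11) and the definition of $k^*$, we have $N_{u_0+k'}\le b_{k'}$ for all $0\le k'<k$. Apply Lemma 7 with
$$u=u_0+k,\qquad a_s=b_{k-s},\qquad q=1,\qquad t=\lceil b_k\vee\sqrt n\,\rceil.$$
By (10), each value of $k$ contributes probability at most $(b_k/(et))^t\le e^{-\sqrt n}$. The total is at most $k^*e^{-\sqrt n}$, which is at most $n^{-r}/3$ for $n\ge n_0$.

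Suppose instead that $r>n^{1/4}$. Apply Lemma 7 once, with
$$u=u_0+g,\qquad a_s=b_{g-s},\qquad q=r,\qquad t=\lceil\sqrt n\,\rceil.$$
Here $A=G$, by (11). Since $u_1\ge u_0+gr$, the probability in (12) is at most
$$(2en\,2^{-r})^t\le2^{-r\sqrt n/2}\le n^{-r}/3$$
for $n\ge n_0$. This proves (12).

**Step 3: the top layers.** Apply Lemma 7 with $u=u_1+g$, all $a_s=\sqrt n$, $q=6r$ and $t=1$. For $n\ge n_0$,
$$\rho\le\frac{3K^Q}{\alpha\sqrt n}\le n^{-1/3}\le\frac12.$$
Therefore
$$
\pi\big(G\cap\{N_{u_1}\le\sqrt n\}\cap\{N_{u_1+6gr}\ge1\}\big)\le2e\sqrt n\,n^{-2r}\le n^{-r}/3.\tag{13}
$$

Lemma 6 also gives $\pi(G^c)\le n^{-r}/3$. Together with (12) and (13), this shows that, with probability at least $1-n^{-r}$, every height is below $u_1+6gr$. In that case every bin satisfies
$$
\ell_i=L+\frac{h_i+c_i}g\le L+\frac{u_1}g+6r+1\le\frac mn+\Lambda+(50B+10)r.
$$

**Small $n$.** If $2\le n<n_0$, Lemma 6 gives $\max_i\ell_i\le L+50rn_0$ with probability at least $1-e^{-rn}\ge1-n^{-r}$. Since $\Lambda\ge-1$, the theorem follows after enlarging $C$. ∎

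## 5. Proof of Theorem 2

In this section put
$$
\lambda=(1+\beta)^{-1/2},\qquad L=\Big\lceil\frac mn+\frac2{1-\lambda}\Big\rceil,\qquad\Psi(\ell)=\prod_i\lambda^{2(\ell_i-L)_+}.
$$
Every weight is $1$ or $1/(1+\beta)$. Thus, for $x=|S|/n$,
$$
\sum_{i\in S}p_i\ge\frac x{1+\beta(1-x)}\ge x-\beta x(1-x)\ge D(S).
$$
So $\Psi$ is feasible, and by Lemma 3 it remains to bound the maximum under $\pi$.

Let $Y_1,\dots,Y_n$ be independent, with common law
$$
\nu(k)\propto\frac{(L/\lambda)^k\,\lambda^{2(k-L)_+}}{k!}\qquad(k\ge0).
$$
Put $Y=\sum_iY_i$. Then $\pi$ is the law of $(Y_1,\dots,Y_n)$ given $Y=m$.

The ratio $\nu(k+1)/\nu(k)$ equals $L/(\lambda(k+1))\ge1/\lambda$ for $k<L$, and equals $\lambda L/(k+1)\le\lambda$ for $k\ge L$. It decreases in $k$, so $\nu$ is log-concave. For integers $t\ge0$, the same bounds give
$$
\Pr[Y_1\ge L+t]\le\lambda^t,\qquad\Pr[Y_1\le L-t]\le\lambda^t.
$$
In particular $\mathbb E(L-Y_1)_+\le1/(1-\lambda)$. By Markov's inequality,
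$$
\Pr[Y<m]\le\Pr\Big[\sum_i(L-Y_i)_+>nL-m\Big]\le\frac12.
$$

Next, the law of $Y_1$ given $Y=s$ is stochastically increasing in $s$. This is a case of Efron's monotonicity theorem [10], and can be seen as follows. The law $\tau$ of $Y_2+\dots+Y_n$ is log-concave, since convolution preserves log-concavity [12]. The likelihood ratio between the conditional laws at $s+1$ and $s$ is proportional to $\tau(s+1-k)/\tau(s-k)$, which is nondecreasing in $k$.

It follows that
$$
\pi(\ell_1\ge L+t)\le\Pr[Y_1\ge L+t\mid Y\ge m]\le2\lambda^t.
$$
For $0<\beta\le1$ we have $1-\lambda\ge\beta/4$. Hence $L\le m/n+9/\beta$, and
$$\pi\big(\max_i\ell_i\ge L+t\big)\le2ne^{-\beta t/4}.$$
Take $t=\lceil(4/\beta)\ln(2n/\delta)\rceil$. With probability at least $1-\delta$, the maximum is at most $L+t-1$, which gives the stated bound. ∎

## 6. Computation and scope

**Computation.** For fixed $d$, the strategy of Theorem 1 needs only polynomially many arithmetic operations for initialization and for each insertion. An insertion evaluates (4) and solves a flow problem on $O(n^d)$ vertices.

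For initialization, note that $n_u=X_u-X_{u+g}$ bins have height exactly $u$, and that $N_u=X_u+\dots+X_{u+g-1}$. The total $\pi$-mass of a profile $(n_u)$ is proportional to
$$
\Psi\Big/\prod_u n_u!\,\big((L+\lceil u/g\rceil)!\big)^{n_u}.
$$
Each factor involves $O(d)$ consecutive terms of $(X_u)$. A dynamic program over the heights, storing those terms and the number of balls used, therefore samples the profile in $(m+n)^{O(d)}$ operations. One then assigns the loads uniformly to the bins within each group, and chooses $\sigma$ uniformly given the loads.

**Scope.** Like the basic ModulatedGreedy, our strategies know $m$ and use global load information. Bansal and Kuszmaul also treat a variant in which the benchmark $m$ grows over time up to a bound $M$, with overload $O(\log M)$. We do not address that variant. Our theorems also require fresh options at each insertion. If reinserted balls keep their old options, [3] shows that strategies which ignore ball identities can be forced to overload $m^{\Omega(1)}$ on four bins.
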